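\documentclass[11pt]{article}
\usepackage{fullpage,parskip,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{algo}{Algorithm}

\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\cube}{\{0,1\}^n}
\newcommand{\tm}{\tilde m}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\accept}{\textsc{accept}}
\newcommand{\reject}{\textsc{reject}}

\title{Counting and Sampling a Hidden Set:\\ Tight Bounds for Subcube and Independent-Set Queries}
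\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For many counting problems it is easy to decide whether a partial solution can be completed. How many such decisions does it take to approximate the number of solutions, or to sample one nearly uniformly?

We consider a hidden set $A\subseteq\cube$ accessed by (i) subcube queries, which tell whether a partial assignment extends to an element of $A$, or (ii) independent-set (IS) queries, which test membership in a downward-closed $A$. The first model goes back to Stockmeyer (1985). In both models, the best general upper bound we know of was $2^{n/2}\poly(n)$.

We determine both complexities up to $\poly(n)$ factors, for counting and for sampling, as functions of $|A|$. The worst case is $(4-2\sqrt2)^n\approx1.1716^n$ for subcube queries and approximately $1.0873^n$ for IS queries. In particular, the satisfying assignments of any monotone Boolean function can be approximately counted with $O(1.088^n)$ evaluations. The algorithms are based on canceling a loneliness factor, an idea that Adar and Levi (2026) used for edge sampling.
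\end{abstract}

\tableofcontents

\section{Introduction}

The relation between \emph{deciding} and \emph{approximately counting} depends on which sub-instances the decision procedure can handle. If it tolerates added parity constraints, then polynomially many decisions suffice for counting and for sampling \cite{Sto85,JVV86}. Many efficient decision procedures, such as those for Horn formulas and for hereditary graph properties, tolerate little more than fixing variables. How far does this weaker ability take us?

Let $A\subseteq\cube$ be a non-empty set of unknown size $m$. For $0<\eps\le1/3$ we consider two tasks.
\begin{itemize}
\item \textbf{Approximate counting:} Output a number that lies in $(1\pm\eps)m$ with probability at least $2/3$.
\item \textbf{Almost-uniform sampling:} Output $\bX\in A\cup\{\reject\}$ such that $\Pr[\bX\ne\reject]\ge2/3$, and $\Pr[\bX=x\mid\bX\neq\reject]\in(1\pm\eps)/m$ for every $x\in A$.
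\end{itemize}

A \emph{subcube query} fixes the values of some coordinates and asks whether an element of $A$ agrees with them. Stockmeyer \cite{Sto85} studied the estimation of $m$ from such intersection tests. One can list $A$ with $O(nm)$ queries, or estimate $m$ from $O(2^n/m)$ random points, so $2^{n/2}\poly(n)$ queries suffice for constant $\eps$. Stockmeyer showed that this is essentially optimal if only prefixes may be fixed. For general subcubes his lower bound is $\Omega(2^{n/5})$.\footnote{The bounds of \cite{Sto85} are quoted from memory. No proof in this paper depends on them.} To our knowledge, the correct exponent has remained open.

In the second model, $A$ is an \emph{independence system}: a family of subsets of $[n]$ that is closed under taking subsets. Equivalently, $A$ consists of the independent sets of a hypergraph of unbounded rank. An \emph{independent-set} (IS) query asks whether a given set belongs to $A$. A subcube meets $A$ exactly when its smallest element does, so the $2^{n/2}$ bound applies here too. We are not aware of a better one for general independence systems.

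\subsection{Our results}

We determine the exponent in both models. Logarithms are in base $2$, $h$ is the binary entropy function, and $h^{-1}$ takes values in $[0,1/2]$. For $0\le\rho\le1$ let
\[
\varphi(\rho)=h(\rho)-\inf_{\lambda>0}\Big[(1-\rho)\log(1+\lambda)+\rho\log\Big(1+\frac1{2\lambda}\Big)\Big],
\qquad
\psi(\rho)=\rho-\rho\, h\Big(\frac{h^{-1}(\rho)}{\rho}\Big),
\]
with $\psi(0)=0$. Both functions are non-negative. In the following theorems $\rho=\lfloor\log m\rfloor/n$. The algorithms know $n$ but not $m$.

\begin{theorem}[Rephrase of Lemma \ref{lem:sub-main}]\label{th:sub}
Let $R=2^{n\varphi(\rho)}$. Approximate counting can be done with $R\cdot\poly(n)/\eps^2$ subcube queries in expectation, and almost-uniform sampling with $R\cdot\poly(n)\log(1/\eps)$.
\end{theorem}

The dependence on $m$ and $n$ is optimal up to the polynomial factor.

\begin{theorem}[Rephrase of Lemma \ref{lem:sub-lb}]
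For every $1\le m\le2^{n-3}$ there is a set of size $m$ on which every algorithm for either task makes at least $2^{n\varphi(\rho)}/\poly(n)$ subcube queries in expectation.
\end{theorem}

The function $\varphi$ is largest at $\rho=1/2$ (Lemma \ref{lem:phi}). Hence, for constant $\eps$, the worst-case complexity is $(4-2\sqrt2)^n\approx2^{0.2284n}$ up to $\poly(n)$ factors.

For independence systems a different sampler does better, and it is again optimal.

\begin{theorem}[Rephrase of Lemma \ref{lem:is-main}]\label{th:is}
Let $R=2^{n\psi(\rho)}$. For independence systems, approximate counting can be done with $R\cdot\poly(n)/\eps^2$ IS queries in expectation, and almost-uniform sampling with $R\cdot\poly(n)\log(1/\eps)$.
\end{theorem}

\begin{theorem}[Rephrase of Lemma \ref{lem:is-lb}]
For every $1\le m\le2^{n-3}$ there is an independence system of size $m$ on which every algorithm for either task makes at least $2^{n\psi(\rho)}/\poly(n)$ IS queries in expectation.
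\end{theorem}

Numerically, $\max\psi\approx0.1207$, attained near $\rho=0.55$, and $2^{\max\psi}\approx1.0873$. Apart from answering the queries, our algorithms run within the same bounds in expected time. This gives the following.

\begin{corollary}\label{cor:time}
If the subcube queries to $A$ can be answered in time $t$, then $|A|$ can be approximated in expected time $O(1.172^n\,t/\eps^2)$. If $A$ is closed downward (or upward) and membership can be tested in time $t$, then expected time $O(1.088^n\,t/\eps^2)$ suffices. The same holds for sampling, with $\log(1/\eps)$ in place of $1/\eps^2$.
\end{corollary}

The first bound covers Horn formulas of any width. The second covers hitting sets, dominating sets, feedback vertex sets and the satisfying assignments of monotone circuits. We have not tried to optimize the polynomial factors, which are large.

\subsection{Related work}

Our starting point is the work of Adar and Levi \cite{AL26} on sampling an edge of a graph with IS and local queries. Their samplers are biased by factors that are probabilities of repeatable experiments, and they divide by a factor by waiting for the first success of its experiment. A similar waiting time appears in the DNF counter of Karp, Luby and Madras \cite{KLM89}. The line of work \cite{BHR20,CLW20,DLM24,AL26} uses IS queries to count or sample \emph{edges}, whereas we count the independent sets themselves. For matroids the latter takes polynomial time \cite{ALOV19}. Ron and Tsur \cite{RT16} study hidden-set size estimation for several families of query sets.

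In exponential-time algorithms, the combination of listing and uniform sampling was used by Thurley \cite{Thu12}. It gives $2^{n/2}$ when decision is easy; see also \cite{Bak16}. Clinch, Gaspers, Mackenzie and Wang \cite{CGMW26} recently developed it into a framework whose cost is the square root of a search-tree bound. With problem-specific branching, they approximately count the independent sets of a graph in time $O^*(1.1869^n)$, improving on $O^*(1.2041^n)$ \cite{GLR21}. The corresponding bounds for \#2-SAT are about $1.237^n$ \cite{Wah08,CGMW26}. Corollary \ref{cor:time} improves both without using the structure of the problem.

A refutation of the Exponential Time Hypothesis has recently been claimed (see \cite{DiL26}). If it is correct, then by \cite{DL21} these two bounded-width problems have subexponential approximation schemes, which supersede our bounds for them. That argument does not cover unbounded width or circuits, and it has no bearing on query complexity.

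\section{Conceptual overview}

Assume for now that we know an integer $\mu\approx\log m$. Both algorithms draw a random \emph{cluster}: a multiset of elements of $A$ that can be listed efficiently, and in which every element appears about $2^{-\mu}$ times on average. They return a uniform member of the cluster, if it is not empty.
\begin{itemize}
\item \textbf{Subcube sampler:} Fix about $\mu$ random coordinates to random values. The cluster consists of the elements of $A$ in the resulting subcube.
\item \textbf{Branching sampler:} Draw a random set from a Hamming ball of volume about $2^\mu$. From the boundary of the ball, grow independent supersets by a branching process.
\end{itemize}

\paragraph{Factors}
An element $x$ is returned with probability proportional to its \emph{loneliness factor} $\cL_x$, the expected reciprocal size of a cluster as seen from $x$. In \cite{AL26}, the factor of this name is the probability that an edge is alone in a sparse vertex set, and it is at least a constant for edges of low degree. Our factors may be exponentially small, and we can bound them only for most elements.

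\paragraph{Canceling the factors}
Given $x$, we can cheaply toss a coin of bias $\cL_x$. Following \cite{AL26}, we weight $x$ by the truncated waiting time for this coin. A small factor makes the wait long, but it makes $x$ proportionally rare. A round therefore has polynomial expected cost. The number of rounds is governed by the truncation point, which should be about $1/\cL_x$ for most $x$.

\paragraph{Bounding the factors}
The main work is to show that, up to polynomial factors, the typical loneliness factor is smallest when $A$ is itself a subcube. This is also the set that we hide in the lower bounds. For the subcube sampler we prove a weighted projection inequality by induction on $n$. It is related to the bound $|B|^{\log(1+p)}$ of Bollob\'as and Radcliffe \cite{BR95} on the expected size of a density-$p$ projection of a set $B$. We additionally have to account for competing points outside $B$, and to control the number of fixed coordinates. For the branching sampler we use the entropic Kruskal--Katona argument of Chao and Yu \cite{CY24} at the first level, and a supermartingale to carry the bound through all the later levels.

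\paragraph{Reaching every element}
The above yields an additive estimate of $m$. To sample \emph{every} element with the right probability, including those whose factor is too small, we choose the coordinates one at a time. A padding argument lets us use the same $n$ and $\mu$ in all the estimates along the way.

\section{Preliminaries}

\subsection{Notation scheme}

\paragraph{Sets and subcubes}
We identify $\cube$ with the subsets of $[n]$. For $x\in\cube$ and $S\subseteq[n]$, $T(x,S)$ is the subcube of points that agree with $x$ on $S$. An input is \emph{legal} if it is any subset of $\cube$ (subcube model) or any downward-closed one (IS model). Subroutines may also be called on the empty set.

\paragraph{Multisets}
For a multiset $C$, $C(x)$ is the multiplicity of $x$, $C(B)=\sum_{x\in B}C(x)$, and $|C|$ is the total multiplicity. We use the same notation for weight functions, and we set $0/0=0$.

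\paragraph{Advice}
Most procedures receive an integer $\mu\in\{0,\dots,n\}$. We always write $\tm=2^{\mu+2}$.

\subsection{A few technical lemmas}

We use the following standard facts. For $0\le j\le n$, $\binom nj\ge2^{nh(j/n)}/(n+1)$. For $j\le n/2$, $\sum_{i\le j}\binom ni\le2^{nh(j/n)}$. For $t\ge2j$, $\binom{t+1}j\le2\binom tj$. If the mean of a binomial variable is an integer, then it is also a median. Finally, a non-negative supermartingale whose first term has mean $a$ ever reaches $a'>0$ with probability at most $a/a'$ (Ville's inequality).

\begin{lemma}[Technical lemma]\label{lem:two}
For $1\le r\le2$ and $a,b\ge0$, we have $(a+b)^r\le a^r+b^r+(2^r-2)(ab)^{r/2}$.
\end{lemma}
\begin{proof}
The function $t^r-(1-t)^r-(2t-1)$ is concave on $[1/2,1]$ and vanishes at both ends, so it is non-negative there. By homogeneity, $(a+b)^{r-1}(a-b)\le a^r-b^r$ whenever $a\ge b>0$.

The lemma is trivial if $ab=0$. Otherwise we may assume that $a=e^z$ and $b=e^{-z}$ with $z\ge0$. The derivative of $(a+b)^r-a^r-b^r$ in $z$ is $r[(a+b)^{r-1}(a-b)-(a^r-b^r)]\le0$, and its value at $z=0$ is $2^r-2$.
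\end{proof}

The next lemma, in which $H$ is Shannon entropy, follows the argument of \cite{CY24}.

\begin{lemma}[Entropic Kruskal--Katona]\label{lem:kk}
Let $0\le j\le k\le t$ be integers and let $B$ be a family of at least $\binom tk$ sets of size $k$. If $\by$ is a uniform $j$-subset of a uniform member of $B$, then $H(\by)\ge\log\binom tj$.
\end{lemma}
\begin{proof}
Assume $j\ge1$. Let $(\bX_1,\dots,\bX_k)$ be a uniform ordering of a uniform member of $B$, and let $s_i=2^{H(\bX_i\mid\bX_{<i})}$. Then $s_1\cdots s_k=k!\,|B|$ and $s_1\cdots s_j=j!\,2^{H(\by)}$.

For $i<k$, the tuples $(\bX_{<i},\bX_i,\bX_{i+1})$ and $(\bX_{<i},\bX_i,\bX_i)$ have disjoint supports. Mixing them in the ratio $s_{i+1}:1$ gives a tuple of entropy $\log(s_1\cdots s_i(s_{i+1}+1))$. Deleting either of the last two entries of the mixture leaves the distribution of $(\bX_{<i},\bX_i)$. By conditional subadditivity, its entropy is at most $\log(s_1\cdots s_{i-1}s_i^2)$. Hence $s_i\ge s_{i+1}+1$.

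If $s_j\ge t-j+1$, then $s_1\cdots s_j\ge t!/(t-j)!$. Otherwise $s_i\le t-i+1$ for all $i>j$, and
\[s_1\cdots s_j\ge k!\binom tk\cdot\frac{(t-k)!}{(t-j)!}=\frac{t!}{(t-j)!}.\qedhere\]
\end{proof}

\begin{lemma}[Technical lemma]\label{lem:phi}
The maximum of $\varphi$ is $\varphi(1/2)=\log(4-2\sqrt2)$.
\end{lemma}
\begin{proof}
We have $\varphi(0)=\varphi(1)=0$, and substituting $1/(2\lambda)$ for $\lambda$ shows that $\varphi(\rho)=\varphi(1-\rho)$. For $0<\rho<1$, the minimized expression is strictly convex in $\ln\lambda$. At its minimum, $p=\lambda/(1+\lambda)$ and $q=1/(1+2\lambda)$ satisfy $(1-\rho)p=\rho q$. Implicit differentiation gives
\[\varphi''(\rho)\ln2=\frac{(p+q)^2}{(1-\rho)p(1-p)+\rho q(1-q)}-\frac1{\rho(1-\rho)}=\frac1{\rho(1-\rho)}\Big(\frac{p+q}{2-p-q}-1\Big).\]
This is negative since $p+q<1$, so the maximum is at $\rho=1/2$. There $\lambda=1/\sqrt2$, and $2^{\varphi(1/2)}=2/(1+1/\sqrt2)=4-2\sqrt2$.
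\end{proof}

\section{Common samplers}

Here we state what is needed from a query model, and describe the two procedures that both algorithms share.

\subsection{Cluster samplers}

\begin{definition}[Cluster sampler]\label{def:cluster}
A \emph{cluster sampler with overhead} $R=R(n,\mu)\in[1,2^n]$ receives $\mu$ and oracle access to a legal input $A$, and generates a random multiset $\bC$ of elements of $A$. For a number $W=W(n,\mu)$ and a polynomial $K=K(n)\ge1$, it satisfies:
\begin{itemize}
\item[(C1)] $\tm/K\le W\le\tm$, and $\E[\bC(x)]=1/W$ for every $x\in A$. Define \emph{the cluster seen from $x$}, denoted by $\bC_x$, through $\Pr[\bC_x=C]=W\cdot C(x)\cdot\Pr[\bC=C]$.
\item[(C2)] Always $|\bC|\le2^K$. Both $\bC$ and $\bC_x$ (for a given $x\in A$) can be read by \emph{requests}, each returning the next member or reporting the end. The first $i$ requests cost at most $Ki$ queries.
\item[(C3)] For all $B\subseteq A'\subseteq A$ with $|A'|\le\tm$,
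\[\E\left[\frac{\bC(B)}{\bC(A')}\right]\ge\frac1{KR}\left(\frac{|B|}{\tm}\right)^3.\]
\end{itemize}
\end{definition}

These conditions are required even when $\mu$ is far from $\log|A|$. By the definition of $\bC_x$, every function $f$ satisfies
\begin{equation}\label{eq:bias}
\E[\bC(x)f(\bC)]=\E[f(\bC_x)]/W.
\end{equation}

\subsection{Lone-element sampler}

The \emph{loneliness factor} of $x\in A$ is $\cL_x=\E[1/|\bC_x|]$. It is positive, and it is at most $1$ since $\bC_x$ contains $x$.

\begin{algo}[\textsc{Sample-Lone-Element}$(A;\mu)$]\leavevmode
\begin{enumerate}
\item Read all of $\bC$. If it is empty, return \reject.
\item Return a uniform member of $\bC$, counting multiplicities.
\end{enumerate}
\end{algo}

\begin{algo}[\textsc{Loneliness-Event}$(A;\mu,x)$]\leavevmode
\begin{enumerate}
\item Read $\bC_x$ member by member. On receiving the $i$th member, for $i\ge2$, stop and return \reject\ with probability $1/i$.
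\item On reaching the end, return \accept.
\end{enumerate}
\end{algo}

\begin{lemma}\label{lem:lone}
\textsc{Sample-Lone-Element} returns each $x\in A$ with probability $\cL_x/W$, using $1+|A|/W$ requests in expectation. \textsc{Loneliness-Event} accepts with probability $\cL_x$, using at most $K+2$ requests in expectation.
\end{lemma}
\begin{proof}
The first statement follows from (C1) and from \eqref{eq:bias} with $f(C)=1/|C|$. For the second, condition on $|\bC_x|=s$. For $i\le s$, the procedure survives the $i$th member with probability $\prod_{l=2}^i(1-1/l)=1/i$. It therefore accepts with probability $1/s$, and it makes $1+\sum_{i\le s}1/i\le2+\ln s\le K+2$ requests in expectation.
\end{proof}

\section{Counting and sampling procedures}

In this section we assume a cluster sampler with overhead $R$, and derive algorithms for both tasks.

\subsection{Canceling the loneliness factor}

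The following procedure estimates $m^*=\min\{m,\tm\}$. Step 2 contains the truncated waiting time of \textsc{Estimate-Indicator-Inverse} from \cite{AL26}.

\begin{algo}[\textsc{Capped-Count}$(A;\mu,\xi)$, for $0<\xi\le1/2$]\leavevmode
\begin{enumerate}
\item Let $\tau\gets\xi^3/(16K^2R)$, $N\gets\lceil\ln(2/\xi)/\tau\rceil$ and $I\gets\lceil10N/\xi^2\rceil$.
\item In each of $I$ rounds, call \textsc{Sample-Lone-Element}. If it rejects, let $\bY\gets0$. If it returns $x$, call \textsc{Loneliness-Event}$(A;\mu,x)$ until it accepts or $N$ calls are made, and let $\bY$ be the number of calls.
\item Return $\min\{\tm,W\overline{\bY}\}$, where $\overline{\bY}$ is the average over the rounds.
\end{enumerate}
If the total number of requests ever exceeds $50K^2I$, abort and return $\tm$.
\end{algo}

\begin{lemma}\label{lem:mean}
Let $m'=\sum_{x\in A}\big(1-(1-\cL_x)^N\big)$. Then $m^*-\xi\tm\le m'\le m$.
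\end{lemma}
\begin{proof}
The upper bound is clear. Let $\Gamma=\{x\in A:\cL_x\ge\tau\}$. Each element of $\Gamma$ contributes at least $1-\xi/2$ to $m'$, so we are done if $|\Gamma|\ge m^*-\xi\tm/2$.

Otherwise, choose $B\subseteq A\setminus\Gamma$ of size $m^*-|\Gamma|>\xi\tm/2$, and let $A'=B\cup\Gamma$. For $g\ge0$, the ratio $u/(u+g)$ is non-decreasing in $u\ge0$. Hence, by \eqref{eq:bias}, (C1) and (C3),
\[\sum_{x\in A\setminus\Gamma}\cL_x=W\,\E\left[\frac{\bC(A\setminus\Gamma)}{|\bC|}\right]\ge W\,\E\left[\frac{\bC(B)}{\bC(A')}\right]\ge\frac{\tm\,\xi^3}{8K^2R}=2\tau\tm.\]
Since $N\ge1/\tau$, each $x\in A\setminus\Gamma$ contributes at least $1-e^{-\cL_x/\tau}\ge\cL_x/(2\tau)$. Therefore $m'\ge\tm\ge m^*$.
\end{proof}

\begin{lemma}\label{lem:capped}
For every legal $A$, every $\mu$ and every $\xi,\delta\in(0,1/2]$, we can compute $z\ge0$ such that $|z-m^*|\le\xi\tm$ with probability at least $1-\delta$. The worst-case cost is $R(n,\mu)\cdot\poly(n/\xi)\log(1/\delta)$ queries.
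\end{lemma}
\begin{proof}
For complexity, the abort rule limits \textsc{Capped-Count} to $O(K^3I)=R\cdot\poly(n/\xi)$ queries.

For correctness, first ignore the abort rule. Given $x$, the mean of $\bY$ is $(1-(1-\cL_x)^N)/\cL_x$. By Lemma \ref{lem:lone} the factor cancels:
\[\E[W\bY]=W\sum_{x\in A}\frac{\cL_x}W\cdot\frac{1-(1-\cL_x)^N}{\cL_x}=m'.\]
Since $0\le W\bY\le\tm N$, the variance of $W\overline{\bY}$ is at most $\tm Nm'/I\le\xi^2\tm m'/10$. By Chebyshev's inequality, $|W\overline{\bY}-m'|\le\xi\max\{\tm,m'\}$ with probability at least $9/10$. In that case the output is within $\xi\tm$ of $\min\{\tm,m'\}$, and so within $2\xi\tm$ of $m^*$ (Lemma \ref{lem:mean}).

If $m>\tm$, aborting returns the correct value. If $m\le\tm$, then $\E[\bY]\le m/W\le K$. By Lemma \ref{lem:lone} and Wald's identity, a round then makes at most $(1+K)+K(K+2)\le5K^2$ requests in expectation, so we abort with probability at most $1/10$.

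A run thus has error at most $2\xi\tm$ with probability at least $4/5$. We take the median of $O(\log(1/\delta))$ runs with parameter $\xi/2$.
\end{proof}

We call an application of Lemma \ref{lem:capped} a \emph{$\xi$-estimate}. For the analysis, an \emph{ideal execution} is one in which every estimate that violates its error bound is replaced by the true value. A real execution that makes at most $c$ estimates agrees with the ideal one except with probability $c\delta$.

\subsection{Finding the advice}

\begin{algo}[\textsc{Find-Advice}$(A)$]\leavevmode
\begin{enumerate}
\item Go over $\mu\in\{0,\dots,n\}$ in non-decreasing order of $R(n,\mu)$, and compute a $\frac1{16}$-estimate $z$ for each.
\item Return the first $\mu$ for which $\tm/8\le z\le3\tm/4$. If there is none, return \reject.
\end{enumerate}
\end{algo}

\begin{lemma}\label{lem:advice}
In an ideal execution on a non-empty $A$, the returned advice satisfies $\tm/16\le m\le\tm$. Moreover, every advice that is tried has $R(n,\mu)\le R(n,\lfloor\log m\rfloor)$.
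\end{lemma}
\begin{proof}
For $\mu=\lfloor\log m\rfloor$ we have $\tm/4\le m<\tm/2$, so this advice is returned if it is reached. Any returned advice has $\tm/16\le m^*\le13\tm/16$, which also forces $m=m^*$.
\end{proof}

\subsection{Sampling all elements}

We use self-reduction \cite{JVV86} with nested upper bounds, as in \cite{Hub06}. For a prefix $v\in\{0,1\}^i$, let $m_v$ be the number of elements of $A$ that extend $v$. For $0\le d\le i$ define the padded set
\[A_{v,d}=\{0\}^{i-d}\times\{0,1\}^d\times\{y:vy\in A\}\subseteq\cube.\]
It has $2^dm_v$ elements and it is legal. In either model, a query to it costs at most one query to $A$.

\begin{algo}[\textsc{Sample-Core}$(A;\mu)$]\leavevmode
\begin{enumerate}
\item Let $v$ be the empty prefix, $U\gets2\tm$ and $\xi\gets1/(8n)$.
\item For $i=0,\dots,n-1$:
\begin{enumerate}
\item Let $d\gets\max\{0,\lfloor\log(\tm/U)\rfloor\}$.
\item For $c\in\{0,1\}$, compute a $\xi$-estimate $z_c$ for $A_{vc,d}$ with advice $\mu$, and let $U_c\gets2^{-d}(z_c+\xi\tm)+2^{-i-1}\tm$.
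\item If $U_0+U_1>(1+1/n)U$, return \reject.
\item Choose $c$ with probability $U_c/((1+1/n)U)$, and set $(v,U)\gets(vc,U_c)$. With the remaining probability, return \reject.
\end{enumerate}
\item If $v\in A$, return $v$ with probability $\min\{1,1/U\}$. In all other cases return \reject.
\end{enumerate}
\end{algo}

At the start of iteration $i$ we always have $U\ge2^{-i}\tm$. Hence $d\le i$, and the padded sets are defined.

\begin{lemma}\label{lem:core}
If $m\le\tm$, then an ideal execution of \textsc{Sample-Core} returns each $x\in A$ with probability exactly $(1+1/n)^{-n}/(2\tm)$.
\end{lemma}
\begin{proof}
We show that $U\ge m_v+2^{-i}\tm$ whenever $v$ has length $i$. This holds initially. Assume that it holds at iteration $i$. If $d=0$, then $2^dm_{vc}\le m\le\tm$. If $d>0$, then $2^dm_{vc}\le2^dU\le\tm$. In both cases $|z_c-2^dm_{vc}|\le\xi\tm$. Since $2^{-d}\tm\le2U$,
\[m_{vc}+2^{-i-1}\tm\le U_c\le m_{vc}+2^{-i-1}\tm+4\xi U.\]
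This maintains the invariant. It also gives $U_0+U_1\le(1+8\xi)U$, so Step 2(c) never rejects.

We claim that from any state $(v,U)$ that satisfies the invariant, each $x\in A$ extending $v$ is returned with probability $(1+1/n)^{-(n-i)}/U$. For $i=n$ this holds because $U\ge m_x=1$. For $i<n$, let $c$ be the next bit of $x$. For every value of $U_c$, backward induction gives the probability
\[\frac{U_c}{(1+1/n)U}\cdot\frac{(1+1/n)^{-(n-i-1)}}{U_c}=\frac{(1+1/n)^{-(n-i)}}U.\qedhere\]
\end{proof}

\begin{lemma}\label{lem:generic}
Assume a cluster sampler, and let $R=R(n,\lfloor\log m\rfloor)$. Approximate counting can be done with $R\cdot\poly(n)/\eps^2$ queries in expectation, and almost-uniform sampling with $R\cdot\poly(n)\log(1/\eps)$.
\end{lemma}
\begin{proof}
Both algorithms call \textsc{Find-Advice}, giving up if it rejects, and then call \textsc{Sample-Core} repeatedly. We choose $\delta$ so that the whole execution agrees with the ideal one except with probability $\delta'=\eps2^{-n}/10$. By Lemmas \ref{lem:advice} and \ref{lem:core}, given the advice, each ideal call succeeds with probability $m(1+1/n)^{-n}/(2\tm)\ge1/(32e)$.

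For sampling, we return the first success among $200$ calls. Ideally each $x\in A$ is returned with the same probability $\sigma/m$, where $\sigma\ge1-e^{-200/(32e)}\ge0.8$. In the real execution, this probability and the success probability $\sigma$ each change by at most $\delta'$, which is a relative error of at most $\eps/8$. Hence the conditional probability of $x$ is in $(1\pm\eps)/m$. Step 3 ensures that only elements of $A$ are returned.

For counting, if $\eps\le2^{-n/2}$ we query all $2^n\le1/\eps^2$ points. Otherwise we make $O(1/\eps^2)$ calls, and multiply the fraction of successes by $2\tm(1+1/n)^n$. By Chebyshev's inequality, the ideal result is in $(1\pm\eps)m$ with probability at least $9/10$.

For complexity, each procedure call makes $O(n)$ estimates, and $\log(1/\delta)=O(n+\log(1/\eps))$. For counting, the latter is $O(n)$. In an ideal execution every estimate has overhead at most $R$ (Lemma \ref{lem:advice}). Other executions have overhead at most $2^n$ and probability at most $2^{-n}$.
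\end{proof}

In the two cluster samplers below, a request also takes expected polynomial time, apart from its queries. The overhead $R(n,\mu)$ only needs to be computed within a constant factor. The bounds of Lemma \ref{lem:generic} therefore hold for the expected running time as well, as used in Corollary \ref{cor:time}.

\section{Using subcube queries}

\subsection{The subcube sampler}

\begin{algo}[\textsc{Cluster-Subcube}$(A;\mu)$]\leavevmode
\begin{enumerate}
\item Draw $\bS\subseteq[n]$, including each coordinate independently with probability $\rho=\mu/n$.
\item With probability $1-\min\{1,2^{|\bS|-\mu}\}$, let $\bC$ be empty and stop.
\item Draw $\by\in\cube$ uniformly, and let $\bC=A\cap T(\by,\bS)$.
\end{enumerate}
\end{algo}

\begin{lemma}\label{lem:sub-basic}
\textsc{Cluster-Subcube} satisfies (C1) and (C2).
\end{lemma}
\begin{proof}
A particular subcube whose set of fixed coordinates is $S$ is selected with probability
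\[\pi(S)=\Pr[\bS=S]\cdot2^{-\mu}\min\{1,2^{\mu-|S|}\}.\]
So every $x\in A$ belongs to $\bC$ with the same probability $1/W=\sum_S\pi(S)$. Since $\Pr[|\bS|\le\mu]\ge1/2$, we have $2^\mu\le W\le2^{\mu+1}$.

To generate $\bC_x$, draw $S$ with probability $W\pi(S)$ and take $A\cap T(x,S)$. The elements of $A$ in a subcube can be listed by a depth-first search over its free coordinates, with $O(n)$ queries per request.
\end{proof}

\subsection{A weighted projection inequality}

Fix $\lambda_0>0$ and let $\Lambda=[\lambda_0/2,\lambda_0]$. Put $p(\lambda)=\lambda/(1+\lambda)$ and $r(\lambda)=1+\log(1+p(\lambda))\in(1,2)$. For integers $i,s$ and $n,M\ge0$, define
\[w(i)=\min_{\lambda\in\Lambda}\lambda^i=\lambda_0^i\min\{1,2^{-i}\},\qquad
G(n,s,M)=\min_{\lambda\in\Lambda}\ \lambda^{-s}(1+\lambda)^nM^{r(\lambda)}.\]
For a single value of $\lambda$, the next lemma would follow from Lemma \ref{lem:two} with no loss. The loss arises because the terms have different minimizers.

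\begin{lemma}\label{lem:step}
Let $n\ge1$, and let $M_0,M_1\ge0$ be integers whose sum $M$ satisfies $1\le M\le2^n$. Then
\[\Big(\sum_{c=0}^1\sqrt{G(n-1,s-1,M_c)}\Big)^2+\sum_{c=0}^1G(n-1,s,M_c)\ \ge\ e^{-576/n}\,G(n,s,M).\]
\end{lemma}
\begin{proof}
Write $\lambda=e^\ell$. The natural logarithm of the expression minimized in $G(n,s,M)$ is
\[F(\ell)=-s\ell+\ln M+(n-\log M)\ln(1+\lambda)+\log M\cdot\ln(1+2\lambda).\]
Let $\lambda^*=e^{\ell^*}$ be its minimizer in $\Lambda$. Put $p=p(\lambda^*)$, $r=r(\lambda^*)$, $p_1=p$ and $p_0=1-p$. Let $\sigma(\lambda)=\lambda/(1+\lambda)^2$ and $\sigma=\sigma(\lambda^*)=p_0p_1$. When $\lambda$ changes by some factor, each of $p(\lambda)$, $1-p(\lambda)$ and $\sigma(\lambda)$ changes by at most that factor. Hence, on $\Lambda$,
\[F''(\ell)=(n-\log M)\sigma(\lambda)+\log M\cdot\sigma(2\lambda)\ge\frac{n\sigma}4,
\quad\text{and so}\quad
F(\ell)\ge F(\ell^*)+\frac{n\sigma}8(\ell-\ell^*)^2.\]

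Consider $J\in\{0,1\}$ and an index $c$ with $M_c\ge1$. Put $t_c=M_c/M$ and $u_c=\log(1/t_c)$. Then $\ln G(n-1,s-J,M_c)$ is the minimum of $F+D$, where
\[D(\ell)=J\ell-\ln(1+\lambda)+r(\lambda)\ln t_c.\]
We have $e^{D(\ell^*)}=p_Jt_c^r$, and on $\Lambda$,
\[|D'(\ell)|=\Big|J-p(\lambda)-\frac{u_c\lambda}{(1+\lambda)(1+2\lambda)}\Big|\le L:=2(1-p_J)+2\sigma u_c.\]
Thus $F+D$ falls below its value at $\ell^*$ by at most
\[\max_{z\ge0}\Big(Lz-\frac{n\sigma}8z^2\Big)=\frac{2L^2}{n\sigma}\le\frac{16}n\Big(\frac{(1-p_J)^2}{\sigma}+\sigma u_c^2\Big)\le\frac{16}n\Big(\frac1{p_J}+u_c^2\Big).\]
That is,
\[\frac{G(n-1,s-J,M_c)}{G(n,s,M)}\ge p_J\,t_c^r\exp\Big(-\frac{16}n\Big(\frac1{p_J}+u_c^2\Big)\Big).\]

Substitute these bounds and expand the square, omitting indices with $M_c=0$. The left side of the lemma, divided by $G(n,s,M)$, is at least a sum of at most six terms $\alpha_ie^{-16\kappa_i/n}$. Here $(\alpha_i,\kappa_i)$ ranges over
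\[\Big(p_1(t_ct_{c'})^{r/2},\ \frac1{p_1}+\frac{u_c^2+u_{c'}^2}2\Big)\quad\text{and}\quad\Big(p_0t_c^r,\ \frac1{p_0}+u_c^2\Big).\]
Since $r\ge1$ and $\sqrt t\log^2(1/t)\le5$ on $(0,1]$, every term has $\alpha_i\kappa_i\le6$. Since $2p=2^r-2$, Lemma \ref{lem:two} gives
\[\alpha:=\sum_i\alpha_i=t_0^r+t_1^r+2p(t_0t_1)^{r/2}\ge1.\]
By Jensen's inequality, the sum is at least $\alpha\exp(-16\cdot36/(n\alpha))\ge e^{-576/n}$.
\end{proof}

\begin{lemma}\label{lem:proj}
Let $B\subseteq\cube$ be non-empty, and let $\omega\ge0$ be a weight function on $\cube$ that is positive on $B$. Put $\gamma_n=\prod_{i=1}^ne^{-576/i}$. For every integer $s$,
\[\sum_{x\in B}\sum_{S\subseteq[n]}\frac{w(|S|-s)}{\omega(T(x,S))}\ \ge\ \gamma_n\,\frac{G(n,s,|B|)}{|\omega|}.\]
\end{lemma}
\begin{proof}
We use induction on $n$. For $n=0$ both sides equal $w(-s)/|\omega|$. For $n\ge1$, split $B$ and $\omega$ according to the last coordinate into $B_0,B_1$ and $\omega_0,\omega_1$ on $\{0,1\}^{n-1}$. Sums over $c$ below omit empty sets $B_c$.

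To the terms with $n\in S$, apply the induction hypothesis with $(B_c,\omega_c,s-1)$. By Cauchy--Schwarz, they contribute at least
\[\gamma_{n-1}\sum_c\frac{G(n-1,s-1,|B_c|)}{|\omega_c|}\ge\frac{\gamma_{n-1}}{|\omega|}\Big(\sum_c\sqrt{G(n-1,s-1,|B_c|)}\Big)^2.\]
To the terms with $n\notin S$, apply it with $(B_c,\omega_0+\omega_1,s)$. They contribute at least
\[\frac{\gamma_{n-1}}{|\omega|}\sum_cG(n-1,s,|B_c|).\]
Lemma \ref{lem:step} completes the induction.
\end{proof}

\subsection{Factor lower bound}

\begin{lemma}\label{lem:sub-main}
\textsc{Cluster-Subcube} is a cluster sampler with overhead $R=2^{n\varphi(\mu/n)}$. Consequently, Theorem \ref{th:sub} holds.
\end{lemma}
\begin{proof}
By Lemmas \ref{lem:generic} and \ref{lem:sub-basic}, it remains to prove (C3). Let $B$ be non-empty and let $\beta=|B|/\tm\le1$. If $\mu=0$ the expectation in (C3) is $|B|/|A'|$, and if $\mu=n$ it is $|B|/2^n$. Both are at least $\beta$.

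Otherwise, take $\lambda_0=\rho/(1-\rho)$. Then $\Pr[\bS=S]=2^{-nh(\rho)}\lambda_0^{|S|-\mu}$, and so $\pi(S)=2^{-\mu-nh(\rho)}w(|S|-\mu)$. Apply Lemma \ref{lem:proj} with $s=\mu$, taking $\omega$ to be the indicator of $A'$:
\[\E\left[\frac{\bC(B)}{\bC(A')}\right]=\sum_{x\in B}\sum_{S}\frac{\pi(S)}{|A'\cap T(x,S)|}\ge\gamma_n2^{-\mu-nh(\rho)}\,\frac{G(n,\mu,|B|)}{\tm}.\]
Since $1\le r(\lambda)\le2$,
\[\frac{|B|^{r(\lambda)}}{\tm}\ge\beta^2\,2^{\mu(r(\lambda)-1)}=\beta^2\Big(\frac{1+2\lambda}{1+\lambda}\Big)^\mu.\]
The expectation is therefore at least
\[\gamma_n\beta^2\,2^{-nh(\rho)}\inf_{\lambda>0}(1+\lambda)^{n-\mu}\Big(1+\frac1{2\lambda}\Big)^\mu=\frac{\gamma_n\beta^2}R.\]
This proves (C3), because $\gamma_n\ge(en)^{-576}$.
\end{proof}

\section{Using IS queries}

In this section $A$ is downward closed. Given $\mu$, we use the parameters
\[b=h^{-1}(\mu/n),\qquad j=\lfloor bn\rfloor,\qquad W=\sum_{i\le j}\binom ni,\qquad R=2^{n\psi(\mu/n)},\qquad R'=2^\mu\Big/\binom\mu j.\]

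\begin{lemma}\label{lem:params}
We have $j\le\mu/2$, $\ 2^\mu/(n+1)^2\le\binom nj\le W\le2^\mu$, and $R\le R'\le e(n+1)^2R$.
\end{lemma}
\begin{proof}
Since $h(b)\ge2b$, we have $j\le bn\le\mu/2$. Also $W\le2^{nh(j/n)}\le2^\mu$. If $j+1\le n/2$, then $\binom nj\ge\binom n{j+1}/n\ge2^\mu/(n+1)^2$. Otherwise $j=\lfloor n/2\rfloor$ and $\binom nj\ge2^n/(n+1)$.

If $\mu=0$, then $R=R'=1$. Otherwise $R=2^{\mu-\mu h(bn/\mu)}$, and $R'$ lies between $2^{\mu-\mu h(j/\mu)}$ and $\mu+1$ times this value. By monotonicity and subadditivity of $h$ on $[0,1/2]$, and since $bn-j<1$,
\[0\le\mu h(bn/\mu)-\mu h(j/\mu)\le\mu h((bn-j)/\mu)\le\log(e\mu).\qedhere\]
\end{proof}

\subsection{The branching sampler}

The sampler resembles the partial backtracking of Purdom \cite{Pur78}, which extends Knuth's estimator \cite{Knu75}. Like monotone local search \cite{FGLS19}, it starts from a random set that it hopes to extend.

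\begin{algo}[\textsc{Cluster-IS}$(A;\mu)$]\leavevmode
\begin{enumerate}
\item Draw a uniform set $y$ among the $W$ sets of size at most $j$. If $y\in A$, create a \emph{particle} at $y$.
\item Every particle, at a set $z$ with $|z|\ge j$, tosses an independent coin of bias $1/(|z|+1)$ for each $v\notin z$. If the coin succeeds and $z\cup\{v\}\in A$, create a new particle at $z\cup\{v\}$, which is treated in the same way.
\item Let $\bC$ be the multiset of the positions of all particles.
\end{enumerate}
\end{algo}

A \emph{chain} to a set $x$ of size $k\ge j$ is a sequence $y_j\subset y_{j+1}\subset\dots\subset y_k=x$ with $|y_l|=l$. It is \emph{realized} if it is the line of ancestors of a particle at $x$.

\begin{lemma}\label{lem:is-basic}
\textsc{Cluster-IS} satisfies (C1) and (C2). If $|x|<j$, then $\bC_x=\{x\}$. Otherwise $\bC_x$ is obtained by drawing a uniform chain to $x$, called the \emph{spine}, and running the process from its first set with the coins along the spine forced to succeed.
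\end{lemma}
\begin{proof}
The case $|x|<j$ is immediate. Let $x\in A$ have size $k\ge j$. There are $k!/j!$ chains to $x$. All their sets belong to $A$, so each is realized with probability $j!/(k!\,W)$. As $\bC(x)$ counts the realized chains, $\E[\bC(x)]=1/W$. The bounds on $W$ are in Lemma \ref{lem:params}.

Forcing a chain is the same as conditioning on its being realized. The spine procedure therefore produces $C$ with probability
\[\sum_{\text{chains}}\frac{j!}{k!}\cdot\frac{\Pr[\bC=C\text{ and the chain is realized}]}{j!/(k!\,W)}=W\cdot C(x)\cdot\Pr[\bC=C].\]
This is the usual spine construction for branching processes \cite{LPP95}. Finally, there are at most $(n+1)!$ particles, and finding the children of a particle costs at most $n$ queries.
\end{proof}

\subsection{Controlling all levels of the spine}

The cluster seen from $x$ tends to be large if the spine passes through a set that lies on many other spines. We show that if the first set of the spine has high entropy, then with noticeable probability no set along the spine is too popular.

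\begin{lemma}\label{lem:levels}
Let $B$ be a non-empty family of $k$-subsets of $[n]$, where $k\ge j$. Let $\by_j\subset\dots\subset\by_k$ be a uniform chain to a uniform member of $B$, and let $P_l$ be the distribution of $\by_l$. Put $g=\max\{0,\log|B|-H(\by_j)\}$. With probability at least $1/(n+1)^2$,
\[P_l(\by_l)\le2^{g+1}/|B|\qquad\text{for all }j\le l\le k.\]
\end{lemma}
\begin{proof}
Let $(\bX_1,\dots,\bX_k)$ be a uniform ordering of a uniform member of $B$, and take $\by_l=\{\bX_1,\dots,\bX_l\}$. Let $\deg(y)$ be the number of members of $B$ that contain $y$, and define
\[\bZ_l=\log\big(|B|\,P_l(\by_l)\big)=\log\deg(\by_l)-\log\binom kl.\]
Then $\bZ_k=0$ and $\E[\bZ_j]\le g$. We need $\bZ_l\le g+1$ for all $l$, so we may assume that $k>j$.

Condition on $\bX_1,\dots,\bX_l$, where $l<k$. The next element has the distribution
\[q(v)=\frac{\deg(\by_l\cup\{v\})}{(k-l)\deg(\by_l)}\qquad(v\notin\by_l),\]
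and hence $\bZ_{l+1}-\bZ_l=\log(l+1)+\log q(\bX_{l+1})$. The remaining sequence is uniform over $(k-l)!\deg(\by_l)$ possibilities, and each of its $k-l$ entries has distribution $q$. By subadditivity,
\[(k-l)H(q)\ge\log\big((k-l)!\deg(\by_l)\big)=\bZ_l+\log\frac{k!}{l!}\ge\bZ_l+(k-l)\log(l+1).\]
So the conditional mean of $\bZ_{l+1}$ is at most $\bZ_l-\bZ_l/(k-l)$. It follows that
\[\frac{\bZ_l}{k-l}+\log n\qquad(j\le l\le k-1)\]
is a supermartingale. It is non-negative, because $\deg(\by_l)\ge1$ and $\binom kl\le n^{k-l}$. By Ville's inequality, it stays below $\frac{g+1}{k-j}+\log n$ with probability at least
\[1-\frac{g+(k-j)\log n}{g+1+(k-j)\log n}\ge\frac1{(n+1)^2},\]
where we used $g\le n$. In that case $\bZ_l\le(g+1)\frac{k-l}{k-j}\le g+1$ for all $l$.
\end{proof}

\begin{lemma}\label{lem:first}
In the setting of Lemma \ref{lem:levels}, if $|B|=\beta\tm$ with $\beta\le1$, then $2^g\le4(n+1)R'/\beta$.
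\end{lemma}
\begin{proof}
Let $t=\max\{k,\lfloor\log|B|\rfloor\}$, so that $\binom tk\le|B|<2^{t+1}$. By Lemma \ref{lem:kk}, $2^g\le\max\{1,|B|/\binom tj\}$. We bound the ratio in three cases.
\begin{itemize}
\item If $t\ge\mu$, it is at most $\tm/\binom\mu j=4R'$.
\item If $2j\le t<\mu$, then $\binom\mu j\le2^{\mu-t}\binom tj$, and the ratio is at most $2R'$.
\item If $t<2j$, then, using $2j\le\mu$,
\[\binom tj=\binom t{t-j}\ge\binom{2(t-j)}{t-j}\ge\frac{4^{t-j}}{n+1}\ge\frac{|B|^2}{(n+1)\tm},\]
and the ratio is at most $(n+1)/\beta$.\qedhere
\end{itemize}
\end{proof}

\subsection{Factor lower bound}

\begin{lemma}\label{lem:is-main}
\textsc{Cluster-IS} is a cluster sampler with overhead $R=2^{n\psi(\mu/n)}$. Consequently, Theorem \ref{th:is} holds.
\end{lemma}
\begin{proof}
By Lemmas \ref{lem:generic} and \ref{lem:is-basic}, it remains to prove (C3). We may assume that $B$ is non-empty and that all its members have the same size $k$, since passing to the most common size loses a factor of at most $(n+1)^3$. Let $\beta=|B|/\tm$. By \eqref{eq:bias} and $W\le\tm$,
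\[\E\left[\frac{\bC(B)}{\bC(A')}\right]=\frac1W\sum_{x\in B}\E\left[\frac1{\bC_x(A')}\right]\ge\beta\cdot\E\left[\frac1{\bC_{\mathbf x}(A')}\right],\]
where $\mathbf x$ is uniform in $B$. If $k<j$, the last expectation is $1$ and we are done. Otherwise let $\by_j\subset\dots\subset\by_k=\mathbf x$ be the spine, and define
\[D(y)=\sum_{z\in A',\ z\supseteq y}\binom{|z|}{|y|}^{-1},\qquad\bD=\sum_{l=j}^kD(\by_l).\]
For every $l$ we have $\sum_{|y|=l}D(y)\le|A'|\le\tm$.

Condition on the spine. Every particle has a last ancestor among the spine particles, possibly itself. For a set $z\supseteq\by_l$ in $A'$, at most $(|z|-l)!$ chains to $z$ follow the spine exactly up to $\by_l$. Each is realized with probability $l!/|z|!$, since none of its remaining coins is forced. Hence the conditional mean of $\bC_{\mathbf x}(A')$ is at most $\bD$. By Jensen's inequality, $\E[1/\bC_{\mathbf x}(A')]\ge\E[1/\bD]$.

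Let $\cE$ be the event of Lemma \ref{lem:levels}. Then
\[\E[\mathbf 1_\cE\,\bD]\le\sum_{l=j}^k\ \sum_{y:\,P_l(y)\le2^{g+1}/|B|}P_l(y)D(y)\le\frac{(n+1)2^{g+1}}\beta.\]
By Cauchy--Schwarz and Lemmas \ref{lem:levels} and \ref{lem:first},
\[\E[1/\bD]\ge\frac{\Pr[\cE]^2}{\E[\mathbf 1_\cE\,\bD]}\ge\frac{\beta}{(n+1)^52^{g+1}}\ge\frac{\beta^2}{8(n+1)^6R'}.\]
Since $R'\le e(n+1)^2R$, this proves (C3).
\end{proof}

\section{Lower bounds}

Both lower bounds hide a random subcube behind a background set that makes most queries uninformative. Such planting arguments are standard \cite{Sto85,CLW20}, and the use of nested inputs to handle sampling follows \cite{AL26}. What the previous sections add is that these simple instances are the hardest ones. Throughout this section, $1\le m\le2^{n-3}$ and $\mu=\lfloor\log m\rfloor$.

\begin{lemma}[Lower bound mechanism]\label{lem:mech}
Let $A$ be a legal input of size $m$. Let $\bQ$ be a random set such that always $|\bQ|\ge4m$ and $A\cup\bQ$ is legal. Assume that every fixed query has different answers on $A$ and on $A\cup\bQ$ with probability at most $\delta$. Then every algorithm for approximate counting or almost-uniform sampling makes at least $1/(3\delta)$ queries on $A$ in expectation.
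\end{lemma}
\begin{proof}
Run the algorithm on both inputs with the same coins. The run on $A$ is independent of $\bQ$. If it makes $q$ queries in expectation, then by the union bound the runs differ with probability at most $q\delta$. It remains to show that they differ with probability at least $1/3$.

For counting, both runs succeed with probability at least $1/3$. Then one output is at most $4m/3$ and the other is at least $8m/3$. For sampling, the run on $A\cup\bQ$ returns an element outside $A$ with probability at least $\frac23\cdot\frac23\cdot\frac34=\frac13$, whereas the run on $A$ never does.
\end{proof}

\subsection{The subcube lower-bound construction}

\begin{lemma}\label{lem:sub-lb}
There is a set of size $m$ on which either task requires $\Omega(2^{n\varphi(\mu/n)}/n^2)$ subcube queries in expectation.
\end{lemma}
\begin{proof}
Let $s=\max\{0,\mu-\lceil\log(2n)\rceil\}$. There is a set $A$ of size $m$ that meets every subcube with at most $s$ fixed coordinates. This is trivial for $s=0$. Otherwise, $m$ independent uniform points miss a given such subcube with probability at most $e^{-m2^{-s}}\le e^{-2n}$, and there are only $3^n$ subcubes. If points repeat, we add arbitrary ones.

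Let $\bQ$ be a subcube with a uniform set of $\mu+3$ free coordinates and uniform values on the others. Let $P(a,f)=\E[2^{-|\bS\setminus\bF|}]$, where $\bS$ and $\bF$ are independent uniform subsets of $[n]$ of sizes $a$ and $f$. A query with $a$ fixed coordinates meets $\bQ$ with probability $P(a,\mu+3)$, which is non-increasing in $a$. Only queries with $a>s$ can miss $A$, so we may take $\delta=P(s,\mu+3)$.

Adding an element to $\bS$, or removing one from $\bF$, increases $|\bS\setminus\bF|$ by at most $1$. Hence $\delta\le2^{\mu-s+3}P(\mu,\mu)\le32n\,P(\mu,\mu)$.

For $|F|=\mu$, the sum $\sum_{|S|=\mu}2^{|S\cap F|}$ is the coefficient of $\lambda^\mu$ in $(1+\lambda)^{n-\mu}(1+2\lambda)^\mu$. Therefore
\[P(\mu,\mu)\le\inf_{\lambda>0}\frac{(1+\lambda)^{n-\mu}(1+2\lambda)^\mu}{(2\lambda)^\mu\binom n\mu}\le(n+1)\,2^{-n\varphi(\mu/n)}.\]
The claim follows from Lemma \ref{lem:mech}.
\end{proof}

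\subsection{The IS lower-bound construction}

\begin{lemma}\label{lem:is-lb}
There is an independence system of size $m$ on which either task requires $\Omega(2^{n\psi(\mu/n)}/n^2)$ IS queries in expectation.
\end{lemma}
\begin{proof}
We use the parameters of Lemma \ref{lem:params}. Let $A$ consist of the first $m$ subsets of $[n]$ in order of size. It is downward closed. It contains all sets of size at most $j$, since $W\le2^\mu\le m$. Let $\bQ$ consist of all the subsets of a uniform set $\bF$ of size $\mu+3$.

A query has different answers only if it has more than $j$ elements and is contained in $\bF$. Considering any $j$ of its elements, and using $j\le\mu/2$, this happens with probability at most
\[\binom{\mu+3}j\Big/\binom nj\le\frac{8(n+1)^2\binom\mu j}{2^\mu}=\frac{8(n+1)^2}{R'}\le8(n+1)^2\,2^{-n\psi(\mu/n)}.\]
The claim follows from Lemma \ref{lem:mech}.
\end{proof}

\end{document}
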